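\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dd}{{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\two}{{\rm II}}
\newcommand{\geu}{g_{\rm Eucl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}

\title[Non-existence of local isometric immersions]{On the non-existence of local $C^2$ isometric immersions of smooth non-positively curved surfaces into $\R^3$}
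\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $C^\infty$ metric of non-positive Gauss curvature on the disc such that no neighbourhood of the origin has a $C^2$ isometric immersion into $\R^3$. Hence the local isometric embedding problem for smooth non-positively curved surfaces has a negative answer. A second smooth metric has strictly negative curvature away from the origin and no local $C^{2,\alpha}$ isometric immersion for any $\alpha>0$. The proof treats the Gauss--Codazzi equations as hyperbolic balance laws for a gas. It combines the weak rigidity of their bounded solutions with a frequency gap created by thin layers of curvature.
\end{abstract}

\maketitle

\section{Introduction}

Can every smooth Riemannian surface be realised in $\R^3$ near each of its points? The question goes back to Schl\"afli; see \cite{hh,hk,yau} for its history. The answer is yes if the metric is analytic, or if the Gauss curvature $\kappa$ does not vanish at the point. It is also yes if one asks only for a $C^1$ immersion, by the theorem of Nash and Kuiper. The difficulty lies with immersions of class $C^2$ or better near a zero of $\kappa$.

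Two PDE formulations have led to positive results. The first is the Darboux equation, which is of Monge--Amp\`ere type. With it, Lin obtained sufficiently smooth local embeddings when $\kappa\geq0$ \cite{lin1} and when $\kappa$ changes sign cleanly \cite{lin2}. Han--Khuri \cite{hk} treated curvatures that vanish to finite order on two transversal curves.

The second is the Gauss--Codazzi system, which is weakly hyperbolic when $\kappa\leq0$. Han--Hong--Lin \cite{hhl} solved it locally for $\kappa\leq0$ under a condition on the zeros of a directional derivative of $\kappa$. Their result covers curvatures that vanish to finite order. For $\kappa<0$, Chen--Slemrod--Wang \cite{csw} read the system as the balance laws of a gas. In this spirit Li \cite{li} constructs $C^{1,1}$ immersions in two moves: the state of the gas is confined to a box, and weak rigidity shows that limits of confined solutions are again solutions.

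On the negative side, Pogorelov \cite{pog} and Nadirashvili--Yuan \cite{ny2} found $C^{2,1}$ metrics with no local $C^2$ immersion. Khuri \cite{khuri} found smooth Monge--Amp\`ere equations with no local $C^3$ solution. A recent preprint of OpenAI \cite{oai} gives a smooth metric with no local $C^\infty$ immersion. Its curvature takes both signs, its proof draws regularity from the elliptic region $\{\kappa>0\}$, and it expressly leaves the case $\kappa\leq0$ unsettled.

For that case, a preprint of Nadirashvili--Yuan from 2002 \cite{ny1} announced a smooth counterexample in the class $C^3$, and one with an isolated zero of $\kappa$ in the class $C^{3,\alpha}$. The later papers \cite{ny2,hk} nevertheless treat the smooth problem as open. We show in \S7 that a lemma on which \cite{ny1} rests cannot hold.

In this paper we settle the case $\kappa\leq0$. We prove that \emph{there is a smooth metric with $\kappa\leq0$ which has no $C^2$ isometric immersion into $\R^3$ on any neighbourhood of the origin} (Theorem \ref{thm:main}). We also prove that \emph{there is a smooth metric with $\kappa<0$ off the origin which has no local $C^{2,\alpha}$ isometric immersion for any $\alpha>0$} (Theorem \ref{thm:isolated}). Each statement is one derivative stronger than its counterpart announced in \cite{ny1}.

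As in \cite{li}, we treat the Gauss--Codazzi system as the balance laws of a gas. By weak rigidity, the metrics that have a solution confined to a given box form a closed set. We show that for small boxes around a form of rank one this set has no interior. The curvature is placed in thin parallel layers, whose strength decays exponentially away from a centre. The layers forbid a range of frequencies, so that sound waves above this range decouple from those below it. Such a wave is trapped in time and can only travel sideways, and it grows as it does so. A tiny bump in the metric emits one of these waves. A bounded solution can send it neither to the left nor to the right, which is a contradiction.

Several ingredients have earlier sources. Oscillating coefficients were used to destroy solvability of linear hyperbolic equations by Colombini--Spagnolo \cite{cs}, and to trap waves by Castro--Zuazua \cite{cz}. Sideways energy estimates are a standard tool for one-dimensional wave equations, and \S4.2 is a simple form of Bony's paralinearisation \cite{bony}. The plan of contradicting regularity on both sides of a small perturbation, followed by a category argument, appears in \cite{oai}. From \cite{ny1} come the final step, in which the second fundamental form is forced to vanish on a closed curve, and the idea of passing to an isolated zero by compactness. What is new is the nonlinear estimate of \S\S4--5. It needs no region of positive curvature, and only an $L^\infty$ bound on the second fundamental form.

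The paper is arranged as follows. In \S2 we derive the balance laws and write them in a mass coordinate. In \S3 we define the layered metrics. In \S4 we establish the frequency gap, and in \S5 we deduce that the layered metrics have no confined solution. The two theorems are proved in \S6, and \S7 contains closing remarks.

\section{The PDEs}

\subsection{Gauss--Codazzi equations}
Consider a smooth metric of negative curvature in geodesic coordinates,
\begin{equation}\label{metric}
g=\dd x^2+A(t,x)^2\,\dd t^2,\qquad \gamma^2:=-\kappa=A_{xx}/A.
\end{equation}
Let $f$ be a $C^{1,1}$ isometric immersion into $\R^3$, with unit normal $\nn$ and second fundamental form $\two\in L^\infty$. Write $L,M,N$ for the components of $\two$ in the orthonormal frame $(\p_x,A^{-1}\p_t)$. The frame $(f_x,A^{-1}f_t,\nn)$ is Lipschitz, so its structure equations hold in distributions. They read
\begin{equation}\label{GC}
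L_t-(AM)_x=A_xM,\qquad M_t-(AN)_x=-A_xL,\qquad LN-M^2=-\gamma^2 .
\end{equation}
The formula $L=-f_x\cdot\nn_x$ defines $L(t,\cdot)\in L^\infty$ for every $t$, and this function depends weak-$*$ continuously on $t$.

\subsection{Hyperbolic balance laws}
Throughout the paper $\e>0$ is a small absolute constant, and the constants in $O(\e)$ are absolute. Suppose that on $[-2,2]^2$, for some constants $H>0$ and $\delta\leq\e$,
\begin{equation}\label{box}
|A-1|+|\nabla A|+|A_{tx}|\leq\delta,\qquad |\two-H\,\dd x^2|\leq2\e H .
\end{equation}

{\bf Step 1: Fluid variables.} Define the density $\rho=AL/H$ and the velocity $u=-AM/L$. By Eq.\,\eqref{box} the state lies in a box $\rho=1+O(\e)$, $u=O(\e)$. Eliminating $N$ from Eq.\,\eqref{GC} gives
\begin{equation}\label{fluid}
\rho_t+(\rho u)_x=\frac{A_t}{A}\rho,\qquad
\Big(\frac{\rho u}{A^2}\Big)_t+\Big(\frac{\rho u^2}{A^2}-\frac{A^2\gamma^2}{H^2\rho}\Big)_x=\frac{A_x}{A}\rho .
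\end{equation}

{\bf Step 2: The mass coordinate.} We adapt the Lagrangian transformation for bounded weak solutions ({\it cf.} Wagner \cite{wagner}). Put $J=\int_0^x(A_t/A)\rho\,\dd x'$. The first equation in \eqref{fluid} says that
\[
\rho\,\dd x+(J-\rho u)\,\dd t=\dd Y
\]
for a Lipschitz function $Y$ with $Y(0,0)=0$. The differential of $(t,x)\mapsto(t,Y)$ is within $O(\e)$ of the identity. As a function of $(t,Y)$, $J$ is bounded and measurable, with $\p_YJ=A_t/A$.

Let $y(t,m)$ solve $y_t=J(t,y)$, $y(0,m)=m$. For $|t|,|m|\leq1$, define $X(t,m)$ by $Y(t,X)=y(t,m)$. Then $y_m=e^\ell$, where
\begin{equation}\label{ell}
\ell(t,m)=\int_0^t(\log A)_t\big(t',X(t',m)\big)\,\dd t' .
\end{equation}
All these changes of variables are bi-Lipschitz. The chain rule gives $X_t=u$ and $\rho X_m=e^\ell$ almost everywhere.

{\bf Step 3: A wave equation.} A balance law $U_t+(uU+P)_x=S$ becomes $(UX_m)_t+P_m=SX_m$, as one sees by changing variables in its weak form. So the second equation in \eqref{fluid} becomes
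\[
\big(e^\ell A^{-2}X_t\big)_t-\big(H^{-2}A^2\gamma^2e^{-\ell}X_m\big)_m=e^\ell A_x/A .
\]
Here and below $A$, its partial derivatives and $\gamma$ are evaluated at $(t,X)$. Multiplying by the Lipschitz function $A^2e^{-\ell}$, we have proved:

\begin{proposition}\label{prop:lag}
Under Eq.\,\eqref{box}, the functions $X,\ell$ are Lipschitz on $[-1,1]^2$, with
\[
X(0,0)=0,\qquad |X_t|+|X_m-1|=O(\e),\qquad |\ell|+|\nabla\ell|=O(\delta).
\]
They satisfy
\begin{equation}\label{wave}
\LL X:=X_{tt}-(aX_m)_m=G,\qquad a=H^{-2}\gamma^2A^4e^{-2\ell},
\end{equation}
where
\begin{equation}\label{G}
G=AA_x+\frac{A_t}{A}X_t+\frac{2A_x}{A}\big(X_t^2-aX_m^2\big)+aX_m\ell_m .
\end{equation}
On the line $t=0$ we have $H\,\dd m=AL\,\dd x$.
\end{proposition}

\subsection{Weak rigidity}
Let $\D$ be the closed unit disc. Let $U$ be an open disc in $\D$, and $\theta\neq0$ a one-form with constant coefficients. Denote by $\FF(U,\theta)$ the set of smooth metrics $g$ on $\D$ for which $(U,g)$ has a $C^{1,1}$ isometric immersion with
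\begin{equation}\label{class}
|\two-\theta\otimes\theta|_g\leq\tfrac{\e}{2}|\theta|_g^2\qquad\text{a.e. in }U,
\end{equation}
for one of the two choices of normal. We need the following elementary case of the weak rigidity used in \cite[\S3]{li}.

\begin{proposition}\label{prop:closed}
$\FF(U,\theta)$ is closed in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
Let $g_j\to g$, with immersions $f_j$ that send the centre of $U$ to $0$. The Gauss formula $\nabla^2_{g_j}f_j=\two_j\nn_j$ bounds $f_j$ in $W^{2,\infty}(U)$. Along a subsequence, $f_j$ converges in $C^1$ and weak-$*$ in $W^{2,\infty}$ to an isometric immersion of $g$, and $\nn_j$ converges uniformly. Hence $\two_j\rightharpoonup\two$, and the convex condition \eqref{class} passes to the limit.
\end{proof}

\section{Layered Metrics}

\subsection{Definition}
Fix an integer $n\geq5$ and a number $H>0$. It is essential that $\e$ will depend on neither. Put $\sigma=1/(2000n)$, and let $h\to0$ through values for which $h^\sigma$ is a power of $2$. Set
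\begin{equation}\label{param}
\tau=h^{41},\qquad\delta=h^{1000n},\qquad r=\delta^6,\qquad\eta=r^{n+1/2},\qquad\Lambda=1000n\log(1/\delta).
\end{equation}
Thus $\Lambda$ is logarithmic in $1/h$, and $e^{-\Lambda/20}\leq\eta^2$. We always take $h$ small. Constants $C$, and those implicit in $\asymp$, may depend on $n$ and $H$. They do not depend on $h$ or on the immersion.

Define an envelope and a layer profile by
\[
\Gamma(t,x)=\frac{\delta}{\cosh(\Lambda t)\cosh(\Lambda x)},\qquad b(t)=\frac{1}{1+(h/\tau)^2\sin^2(t/h)} .
\]
If $d(t)$ is the distance from $t$ to $\pi h\mathbb{Z}$, then
\begin{equation}\label{b}
b\asymp(1+d/\tau)^{-2},\qquad b\geq h^{80}/2,\qquad|\nabla^j\log(\Gamma b)|\leq C_j\tau^{-j}\quad(j\geq1).
\end{equation}
Let $A^0$ solve $A^0_{xx}=(\Gamma b)^2A^0$ with $A^0=1$, $A^0_x=0$ at $x=-2$. Fix once and for all a smooth radial function $B$, supported in the unit disc, with $\iint B=1$. The \emph{layered metric} on $\R^2$ is
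\begin{equation}\label{gh}
g_h=\dd x^2+A^2\dd t^2,\qquad A=A^0+r^{n+2}B(t/r,x/r).
\end{equation}
Its curvature is negative, since $r^n\ll\delta^2$. On any fixed compact set, Gr\"onwall's inequality gives
\begin{equation}\label{close}
|\nabla^j(A^0-1)|\leq C_j\delta^2\tau^{-j}\quad(j\geq0),\qquad\|g_h-\geu\|_{C^n}\leq\delta^{3/2}.
\end{equation}

\subsection{Two charts}
The coordinates in Eq.\,\eqref{gh} are suited to the left half of the plane. We need a second chart for the right half, so we isolate the properties that the two share. Let
\[
\square=[-2r,2r]^2,\qquad\Sigma=\{|t|\leq2r,\ x\geq-2r\}.
\]

\begin{definition}
Consider a pair $(A,A^0)$ of smooth positive functions on $[-2,2]^2$, depending on $h$. Write $\gamma^2=A_{xx}/A$ and $\gamma_0^2=A^0_{xx}/A^0$, and assume both are positive. The pair is \emph{admissible} if $A=A^0=1$ and $A_x=A^0_x=0$ at $x=-2$, and
\begin{gather}
|\nabla^jA^0|\leq C_j\delta^{-j}\quad(j\geq0),\qquad\|\log\gamma_0-\log(\Gamma b)\|_{C^2}\leq1,\label{A1}\\
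\gamma^2=\gamma_0^2+r^nB_{xx}(t/r,x/r)+k,\qquad|k|+r|\nabla k|\leq C\delta r^n(\one_\square+r\one_\Sigma).\label{A2}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:charts}
The pair in Eq.\,\eqref{gh} is admissible. Moreover, let $\iota(t,x)=(t,-x)$. There is an embedding $\Phi:[-2,2]^2\to(-3,3)^2$ with $\Phi(0,x)=(0,-x)$ and $\|\Phi-\iota\|_{C^1}\leq\delta$, such that $\Phi^*g_h=\dd x^2+\tilde A^2\dd t^2$ for an admissible pair $(\tilde A,\tilde A^0)$.
\end{lemma}

\begin{proof}
For the first pair, $\gamma_0=\Gamma b$ and $k=(A^{-1}-1)r^nB_{xx}-A^{-1}\gamma_0^2r^{n+2}B$. So the first claim follows from Eq.\,\eqref{close}.

The $x$-axis is a unit-speed geodesic of $g_h$. Take the unit-speed geodesic that crosses it orthogonally at $(0,2)$, with parameter $t$. Let $\Phi(t,x)$ be the point at distance $x+2$ from it along the normal geodesic pointing to the left. These are Fermi coordinates, so $\Phi^*g_h$ has the required form and initial values, and $\Phi(0,x)=(0,-x)$. Define $\Phi^0$ and $\tilde A^0$ in the same way from $\dd x^2+(A^0)^2\dd t^2$. Smooth dependence for the geodesic equation and Eq.\,\eqref{close} give
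\begin{gather*}
\|\Phi-\iota\|_{C^2}+\|\Phi^0-\iota\|_{C^2}\leq C\delta^{3/2},\\
\|\Phi-\Phi^0\|_{C^j}\leq C\|A-A^0\|_{C^{j+1}}\leq Cr^{n+1-j}\qquad(j=0,1).
\end{gather*}

For $j\geq1$, the $j$-th derivatives of the geodesic spray of $A^0$ are $O(\delta^{1-j})$. By induction in the variational equations, the same holds for its flow, and hence for $\Phi^0$. This gives the first bound in Eq.\,\eqref{A1}, since $\tilde A^0$ is the length of $\p_t\Phi^0$. The second holds because $\Gamma b$ is even in $x$ and
\[
\|\log(\Gamma b)\circ\Phi^0-\log(\Gamma b)\circ\iota\|_{C^2}\leq C\tau^{-3}\delta^{3/2}\leq1 .
\]

As $B_{xx}$ is even in $x$, the remainder in Eq.\,\eqref{A2} for the new pair is
\[
r^n\big[B_{xx}(\Phi/r)-B_{xx}(\iota/r)\big]+k\circ\Phi+\big[\gamma_0^2\circ\Phi-\gamma_0^2\circ\Phi^0\big].
\]
Since $\Phi(0)=0$, the first two terms are supported in $\square$, where $|\Phi-\iota|\leq C\delta r$. They obey the required bound. The last term vanishes off $\Sigma$, because there the geodesic has not yet met the support of $A-A^0$. It obeys the bound because $\|\gamma_0^2\|_{C^2}\leq\delta$.
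\end{proof}

\begin{lemma}\label{lem:coef}
Let $(A,A^0)$ be admissible and put $\hat A=A-A^0$. Then the first inequality in Eq.\,\eqref{box} holds, and
\begin{equation}\label{hatA}
|\hat A|+|\hat A_x|+r|\hat A_{tx}|\leq Cr^{n+1}\one_\Sigma,\qquad|\hat A_t|\leq Cr^n(r+|x|)\one_\Sigma .
\end{equation}
In the region $W=\{x\leq|t|+4/\Lambda\}$ we have $\gamma\asymp\gamma_0\asymp\Gamma b$, $|\nabla\log(\gamma/\gamma_0)|\leq1$, and
\begin{equation}\label{lower}
|A^0_t|+|A^0_x|+|A^0_{xx}|+|A^0_{tx}|+|A^0_{txx}|\leq\delta^{1/2}\gamma_0 .
\end{equation}
\end{lemma}

\begin{proof}
Integrate $A^0_{xx}=\gamma_0^2A^0$ and its $t$-derivative from $x=-2$. This bounds $|A^0-1|$ and the left side of Eq.\,\eqref{lower} by $C\tau^{-1}\max_{x'\leq x}\gamma_0^2(t,x')$.

In $W$ this maximum is at most $C\delta\gamma_0(t,x)$. For $x\leq0$ this is clear, and for $x>0$ it follows from $\cosh(\Lambda x)\leq C\cosh(\Lambda t)$. This proves Eq.\,\eqref{lower}.

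Eq.\,\eqref{hatA} follows by integrating $\hat A_{xx}=\gamma^2\hat A+(\gamma^2-\gamma_0^2)A^0$ and its $t$-derivative. The comparison of $\gamma$ with $\gamma_0$ follows from Eq.\,\eqref{A2}, since $\gamma_0\asymp\delta$ on $\Sigma\cap W$.
\end{proof}

\section{The Frequency Gap}

From here to Proposition \ref{prop:sign} we fix an admissible pair and a $C^{1,1}$ immersion satisfying Eq.\,\eqref{box}. We work in the coordinates $(t,m)$ on
\[
\Omega_0=[-3/4,3/4]\times[-3/4,2/\Lambda].
\]
The map $(t,X)$ sends $\Omega_0$ into $W$, with a margin of $1/\Lambda$. The preimages of $\square$ and $\Sigma$ lie in $\square'=\{|t|\leq2r,\ |m|\leq3r\}$ and $\Sigma'=\{|t|\leq2r,\ m\geq-3r\}$, respectively.

\subsection{Weights and frequency cut-offs}
Define the weight $\omega(m)$ by $\omega(0)=1$ and
\[
-\frac{\omega'}{\omega}=\begin{cases}\Lambda/50,&m<-1/250,\\ 7\Lambda,&-1/250<m<0,\\ 1/\delta,&m>0.\end{cases}
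\]
Then $\omega\leq e^{\Lambda/20}$ on $\Omega_0$. Write $\|\cdot\|_\omega$ for the norm of $L^2(\Omega_0,\omega\,\dd t\,\dd m)$.

Let $a^0(t,X,\ell)$ and $G^0(t,X,\ell,X_t,X_m,\ell_m)$ be the expressions in Eqs.\,\eqref{wave}\eqref{G} with $A^0,\gamma_0$ in place of $A,\gamma$. Put $\hat a=a-a^0$ and $\hat G=G-G^0$. Let $\hat\ell$ be the integral \eqref{ell} with $A/A^0$ in place of $A$. By Eqs.\,\eqref{A2}\eqref{hatA},
\begin{gather*}
|\hat a|+r|\hat a_m|\leq Cr^n(\one_{\square'}+\delta r\one_{\Sigma'}),\qquad|\hat\ell_m|\leq Cr^{n+1}\one_{\{m\geq-3r\}},\\
|\hat G|\leq C|\hat a|+Cr^n(r+|m|)\one_{\Sigma'}.
\end{gather*}
Since $\gamma\asymp\delta$ on $\Sigma'\cap\Omega_0$ and $r^{1/2}=\delta^3$, it follows that
\begin{equation}\label{seed}
\delta^{-2}\|\hat a/\gamma\|_\omega+\|\one_{\Sigma'\setminus\square'}\,\hat a_m/\gamma\|_\omega+\|\hat G/\gamma\|_\omega+\|\hat\ell_m\|_\omega\leq C\eta .
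\end{equation}

For $p=(t_p,m_p)$ in $\mathcal P=[-1/2,1/2]\times[-1/2,0]$, let $Q_p$ be the square with centre $p$ and half-side $1/\Lambda$. Set
\begin{gather*}
\Gamma_p=\Gamma(t_p,X(p)),\qquad\xi_p=h^{-31}/\Gamma_p,\\
\omega_p=\omega(m)\,e^{-\Lambda^3(|t-t_p|+|m-m_p|)},\qquad\|F\|_p^2=\iint_{Q_p}\omega_pF^2 .
\end{gather*}
On the doubled square $2Q_p$ we have
\begin{equation}\label{loc}
\gamma\asymp\Gamma_pb(t),\qquad a\asymp\gamma^2,\qquad|a_m|\leq C\Lambda\gamma^2 .
\end{equation}
The frequency $\xi_p$ will be the middle of the gap at $p$.

A quantity is \emph{negligible} if it is $O(h^j)$ for every $j$. We write $F\lesssim F'$ if $F\leq C\Lambda^CF'$ up to a negligible term. Note that $1/\gamma$, $\xi_p$ and $\omega$ are bounded by fixed powers of $1/h$, whereas $\omega_p$ is negligible outside $\frac12Q_p$. So boundary terms on $\p Q_p$ may be discarded.

Fix once and for all a real even Schwartz function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $S_\xi$ be convolution in $m$ with $\xi\psi(\xi m)$, and put $T_\xi=1-S_\xi$. Functions are extended by zero outside their domains. All frequencies below satisfy $\xi\delta\geq1/h$. Hence values at distance more than $\delta$ contribute negligibly to any convolution.

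\begin{lemma}\label{lem:LP}
Let $\xi\delta\geq1/h$ and $j\in\{-1,0,1\}$. Let $F$ be bounded by a fixed power of $1/h$.
\begin{enumerate}
\item If $|K(m)|\leq C_i\,\xi(1+\xi|m|)^{-i}$ for all $i$, then $\|\gamma^j(K*F)\|_p\lesssim\|\gamma^jF\|_p$.
\item If $\beta=(T_\xi-T_{2\xi})F$, then $\xi\|\gamma^j\beta\|_p\lesssim\|\gamma^j\beta_m\|_p\lesssim\xi\|\gamma^j\beta\|_p$. If $|F_m|\leq C$, then $\xi\|\gamma^jT_\xi F\|_p\lesssim\|\gamma^jT_\xi F_m\|_p$.
\item Suppose that $|\p_m^iF|\leq C_ih^{-C}\xi_*^i$ on $2Q_p$ for all $i$, where $\xi_*\leq\min(h^{\sigma/2}\xi,h^{-C})$. Then $T_\xi F$ and $T_\xi F_m$ are negligible on $Q_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\gamma$ and $\omega_p$ vary by a bounded factor over $m$-intervals of length $\delta$. So (1) is Young's inequality. Each estimate in (2) is an instance of (1). For the last one, use $T_\xi=T_{\xi/2}T_\xi$ and $\xi T_{\xi/2}=K*\p_m$, with $K$ as in (1). Part (3) follows from Taylor's formula, since $\int\psi=1$ and all other moments of $\psi$ vanish.
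\end{proof}

We measure the high frequencies of $X$ by the non-increasing function
\[
\NN(s)=\sup\big\{\|\gamma T_\xi X_m\|_p+\|T_\xi X_t\|_p:\ p\in\mathcal P,\ \xi\geq h^{-s}\xi_p\big\},\qquad s\geq-2 .
\]

\begin{lemma}\label{lem:apriori}
We have $\NN(-2)\lesssim e^{\Lambda/40}$. If $p\notin[-0.3,0.3]^2$ and $\xi\geq h^2\xi_p$, then
\[
\|T_\xi X\|_p+\|\gamma T_\xi X_m\|_p+\|T_\xi X_t\|_p\lesssim e^{-\Lambda/10}.
\]
\end{lemma}

\begin{proof}
Take any $p$ and $\xi\geq h^2\xi_p$. The function $v=T_\xi X$ satisfies $|v|\leq C/\xi\leq\Gamma_p$ and $|\nabla v|\leq C$. Test the equation $v_{tt}=\p_mT_\xi(aX_m)+T_\xi G$ with $\omega_pv$. Since $a\leq C\Gamma_p^2$ and $|G|\leq C$, we get $\|v_t\|_p^2\lesssim e^{\Lambda/20}\Gamma_p$. The same bound is immediate for $\|v\|_p^2$ and $\|\gamma v_m\|_p^2$.

Finally, $|t|+|X|\geq0.9(|t|+|m|)$. Hence $\Gamma_p\leq e^{-\Lambda/4}$ for $p\notin[-0.3,0.3]^2$.
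\end{proof}

\subsection{The equation for the high frequencies}
Let
\begin{equation}\label{range}
p\in\mathcal P,\qquad-2\leq s\leq-1,\qquad h^{-s-2\sigma}\xi_p\leq\xi\leq h^{-2}\xi_p .
\end{equation}
Put
\[
\bar X=S_{h^\sigma\xi}X,\qquad\bar\ell=S_{h^\sigma\xi}\ell,\qquad v=X-\bar X,\qquad z=\ell-\bar\ell .
\]
Let $\bar a,\bar G$ be $a^0,G^0$ evaluated on $\bar X,\bar\ell$. Then $|v|\leq\delta$ and $\bar X_m=1+O(\e)$. By definition, $\|\gamma v_m\|_p+\|v_t\|_p\lesssim\NN(s)$.

\begin{lemma}\label{lem:para}
Under Eq.\,\eqref{range} we have
\begin{equation}\label{zest}
\|z_m\|_p\lesssim\NN(s)+\eta,\qquad\xi\|(a-\bar a)/\gamma\|_p\lesssim\xi\|\gamma v\|_p+\delta^{1/4}\NN(s)+\eta .
\end{equation}
Moreover, for each $\xi'\in\{\xi,2\xi\}$,
\begin{equation}\label{para}
\LL\,T_{\xi'}X=\p_m\big[(a-\bar a)\bar X_m\big]+\gamma F,\qquad\|F\|_p\lesssim\xi\|\gamma v\|_p+\delta^{1/4}\NN(s)+\eta .
\end{equation}
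\end{lemma}

\begin{proof}
We start from
\[
\ell_m-\hat\ell_m=\int_0^t(\log A^0)_{tx}(t',X)\,X_m\,\dd t' .
\]
Let $\xi_*=h^{-s-\sigma/2}\xi_p$. If $X$ is replaced by $S_{\xi_*}X$ in this integral, then $T_{h^\sigma\xi}$ of the result is negligible, by Eq.\,\eqref{A1} and Lemma \ref{lem:LP}(3). By Eq.\,\eqref{lower}, the replacement changes the integrand by at most $C\gamma(|T_{\xi_*}X_m|+|T_{\xi_*}X|)$.

Since $|X_t|\leq1$, the function $|t|+|X|$ increases with $|t|$. So for $p'=(t',m_p)$ with $t'$ between $0$ and $t_p$, we have $\xi_{p'}\leq C\xi_p$ and thus $\xi_*\geq h^{-s}\xi_{p'}$. The change in the integrand therefore has norm $\lesssim\NN(s)$ at each such $p'$. Apply Cauchy--Schwarz in $t'$ and sum over a $\Lambda^{-3}$-net of points $p'$. Together with Eq.\,\eqref{seed}, this gives the first bound in Eq.\,\eqref{zest}.

Next, $|a-\bar a|\leq|\hat a|+C\gamma^2(\Lambda|v|+|z|)$. Here $\xi\|\gamma z\|_p\lesssim h^{-\sigma}\delta\|z_m\|_p$. If $Q_p$ meets $\Sigma'$, then $\xi\leq\delta^{-2}$, so $\xi\|\hat a/\gamma\|_p\leq C\eta$ in all cases. This gives the second bound.

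For Eq.\,\eqref{para}, write $aX_m=\bar a\bar X_m+av_m+(a-\bar a)\bar X_m$ and note that $T_{\xi'}v=T_{\xi'}X$. The terms $\p_mT_{\xi'}(\bar a\bar X_m)$ and $T_{\xi'}\bar G$ are negligible by Lemma \ref{lem:LP}(3). Applying $T_{\xi'}$ to Eq.\,\eqref{wave}, we find, up to negligible terms,
\[
\gamma F=-\p_m\big([S_{\xi'},a]v_m\big)-\p_mS_{\xi'}\big[(a-\bar a)\bar X_m\big]+T_{\xi'}(G-\bar G).
\]
The middle term is controlled by Eq.\,\eqref{zest}.

Let $K$ be the kernel of $S_{\xi'}$. An integration by parts shows that $\p_m([S_{\xi'},a]v_m)$ equals
\[
\int\Big\{K''(m-m')\big(a(m')-a(m)\big)-K'(m-m')\big(a_m(m)+a_m(m')\big)\Big\}v(m')\,\dd m' .
\]
By Eq.\,\eqref{loc} and Lemma \ref{lem:LP}(1), it contributes $\lesssim\xi\|\gamma v\|_p$ to $\|F\|_p$.

Finally, Eq.\,\eqref{lower} and $|\ell_m|\leq C\delta$ give
\[
|G-\bar G|\leq|\hat G|+C\delta^{1/2}\gamma\big(|v|+|v_t|+\gamma|v_m|+|z|+|z_m|\big).
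\]
Also $\|v\|_p\lesssim h^{-80}\NN(s)$, because $h^\sigma\xi\gamma\geq h^{80}$ by Eq.\,\eqref{b}. As $\delta^{1/2}h^{-80}\leq\delta^{1/4}$, the proof is complete.
\end{proof}

\subsection{Forbidden frequencies}
The layers enter through the following inequality. Let $I$ be the interval between two consecutive points of $\pi h\mathbb{Z}$. Then, with norms in $L^2(I)$,
\begin{equation}\label{1d}
\|y'\|+h^{-1}\|y\|\leq C(h\tau)^{-1/2}\|by\|+C\tau\|y''/b\|\qquad\text{for all }y\in W^{2,2}(I).
\end{equation}
To prove it, write $y=y_0+y_1$, where $y_1$ is affine and $y_0=0$ on $\p I$. We have $y_0(t)^2\leq d(t)\|y_0'\|^2$ and $\int_Ib^2d\leq C\tau^2$, so $\|by_0\|\leq C\tau\|y_0'\|$. The identity $\|y_0'\|^2=-\int_Iy''y_0$ then gives $\|y_0'\|\leq C\tau\|y''/b\|$. Since $b\asymp1$ within distance $\tau$ of both ends of $I$,
\[
\tau^{1/2}\max|y_1|\leq C\|by_1\|\leq C\|by\|+C\tau\|y_0'\|.
\]
Eq.\,\eqref{1d} follows.

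\begin{lemma}\label{lem:gap}
Under Eq.\,\eqref{range}, the band $\beta=T_\xi X-T_{2\xi}X$ satisfies
\[
\xi\|\gamma\beta_m\|_p+h^{-8}\xi\big(\|\beta_t\|_p+\|\beta\|_p\big)\lesssim h^{-\sigma}\NN(s)+\eta .
\]
\end{lemma}

\begin{proof}
Subtract the two equations \eqref{para}. Since $\xi\|\gamma v\|_p\lesssim h^{-\sigma}\NN(s)$, we get
\[
\LL\beta=\gamma F,\qquad\|F\|_p\lesssim h^{-\sigma}\NN(s)+\eta .
\]
Put $V=\|\gamma\beta_m\|_p$. We have $h^{-29}\leq\Gamma_p\xi\leq h^{-33}$. Hence Lemma \ref{lem:LP}(2) and the equation give
\[
\|b\beta\|_p\lesssim h^{29}V,\qquad\|\beta_{tt}/b\|_p\lesssim h^{-33}\big(V+\|F\|_p/\xi\big).
\]
The weight $\omega_p$ varies by a bounded factor on each interval $I$. Apply Eq.\,\eqref{1d}, in which $(h\tau)^{-1/2}=h^{-21}$ and $\tau=h^{41}$. Summing over $I$ and integrating in $m$, we obtain
\begin{equation}\label{betat}
\|\beta_t\|_p+h^{-1}\|\beta\|_p\lesssim h^8\big(V+\|F\|_p/\xi\big).
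\end{equation}
Now test $\LL\beta=\gamma F$ with $\omega_p\beta$. This gives
\[
V^2\lesssim\|\beta_t\|_p^2+\|\beta\|_p\|\beta_t\|_p+(\delta\xi)^{-1}V^2+V\|F\|_p/\xi .
\]
Insert Eq.\,\eqref{betat} and use $\delta\xi\geq h^{-29}$. After absorbing, $V\lesssim\|F\|_p/\xi$. With Eq.\,\eqref{betat} this proves the lemma.
\end{proof}

We can now show that the part of $X$ above the gap obeys an almost closed linear equation.

\begin{proposition}\label{prop:linear}
We have $\NN(-1)\lesssim\NN(1)+\eta$. For $h^{1/2}\xi_p\leq\xi\leq h^{-2}\xi_p$, the band $\beta$ satisfies
\begin{equation}\label{bands}
h^{-1}\|\gamma\beta_m\|_p+\xi\|\beta_t\|_p+\xi\|\beta\|_p\lesssim h\NN(1)+\eta .
\end{equation}
For $\xi_p\leq\xi\leq2\xi_p$ we have, on $Q_p$,
\begin{equation}\label{linear}
\LL\,T_\xi X=c\,a\,\p_mT_\xi X+\one_{\square'}\hat a_m\bar X_m+\gamma F,\qquad\|F\|_p\lesssim h\NN(1)+\eta,
\end{equation}
where $c=-2\Lambda\tanh(\Lambda X)\bar X_m+O(1)$.
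\end{proposition}

\begin{proof}
Let $h^{-s-2\sigma}\xi_p\leq\xi<h^{-1}\xi_p$. Then $T_\xi X$ is a sum of $O(\Lambda)$ bands and one tail counted in $\NN(1)$. As $h^{-\sigma}/\xi\leq\delta$, Lemma \ref{lem:gap} gives
\[
\NN(s+2\sigma)\lesssim\NN(1)+\delta\,\NN(s)+\eta .
\]
Iterate this $1000n$ times from $s=-2$. The remainder is $\delta^{1000n}\NN(-2)=e^{-\Lambda}\NN(-2)\lesssim\eta$, by Lemma \ref{lem:apriori}. This proves the first claim. Lemma \ref{lem:gap} with $s=-1$ then gives Eq.\,\eqref{bands}.

Now let $\xi_p\leq\xi\leq2\xi_p$ and $s=-1$. The function $v=T_{h^\sigma\xi}X$ differs from each of $T_\xi X$ and $T_{\xi/h}X$ by $O(\Lambda)$ bands covered by Eq.\,\eqref{bands}. Also $\xi\|\gamma T_{\xi/h}X\|_p\lesssim h\NN(1)$. Therefore
\[
\xi\|\gamma v\|_p+\|\gamma\,\p_m(v-T_\xi X)\|_p\lesssim h\NN(1)+\eta .
\]
So the remainder in Eq.\,\eqref{para} has the required size. By Eq.\,\eqref{zest} and $|\bar X_{mm}|\leq C\xi$, so does $(a-\bar a)\bar X_{mm}$.

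It remains to consider $\bar X_m\,\p_m(a-\bar a)$. Eq.\,\eqref{A1} gives
\[
\p_m(a-\bar a)=\hat a_m+a^0_xv_m+O\big(\Lambda^2\gamma^2(|v|+|z|+|z_m|)\big),
\]
where $a^0_x$ is the partial derivative of $a^0$ in its second argument. Moreover $a^0_x/a=-2\Lambda\tanh(\Lambda X)+O(1)$. Take $c=\bar X_ma^0_x/a$ and use Eqs.\,\eqref{seed}\eqref{zest}.
\end{proof}

\section{Non-existence of Confined Solutions}

\subsection{A sideways energy estimate}
Let $m_*=\Lambda^{-3}/4$ and $\Omega=[-0.4,0.4]\times[-0.4,m_*]$. In this section the norm $\|\cdot\|_\omega$ is taken over $\Omega$.

Let $p_i$ run through $\Lambda^{-3}\mathbb{Z}^2\cap\mathcal P$, with $p_0=0$. Choose a smooth partition of unity $\{\chi_i\}$ on $\Omega$, with $\chi_i$ supported in the square of half-side $\Lambda^{-3}$ about $p_i$. We require $|\nabla^j\chi_i|\leq C_j\Lambda^{3j}$, and $\chi_0=1$ on $[-m_*,m_*]^2$. Let $\xi_i\in[\xi_{p_i},2\xi_{p_i})$ be a power of $2$. Fix a cut-off $\zeta$ supported in $(-0.4,0.4)^2$ and equal to $1$ on $[-1/3,1/3]^2$. Define
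\begin{gather*}
w_i=T_{\xi_i}X,\qquad w=\zeta\sum_i\chi_iw_i,\\
E(m)=\int(w_t^2+aw_m^2)\,\dd t,\qquad\EE^2=\int_{-0.4}^{m_*}\omega E\,\dd m .
\end{gather*}
The function $w$ is Lipschitz, with $|\nabla w|\leq C$ and $\sup_t|w|\leq E^{1/2}$ for a.e. $m$.

We claim that
\begin{equation}\label{N1}
\NN(1)\lesssim\EE+\eta .
\end{equation}
Points $p\notin[-0.3,0.3]^2$ are covered by Lemma \ref{lem:apriori}. Near any other $p$ we have $X-w=\sum\chi_iS_{\xi_i}X$ with $\xi_i\leq C\xi_p$. So for $\xi\geq h^{-1}\xi_p$ the function $T_\xi\nabla(X-w)$ is negligible on $Q_p\cap\{m\leq m_*/2\}$, as in Lemma \ref{lem:LP}(3). The weight is negligible for $m\geq m_*/2$, and Eq.\,\eqref{N1} follows from Lemma \ref{lem:LP}(1).

\begin{lemma}\label{lem:patch}
Put $\mu=h^{1/2}\EE+h^{-1/2}\eta$. On $\Omega$ we have
\begin{equation}\label{weq}
\LL w=c\,a\,w_m+F_0+\gamma F_1+F_2+F_3,
\end{equation}
where $c=-2\Lambda\tanh(\Lambda X)(1+O(\e))+O(1)$ and $F_0=\one_{\square'}\hat a_m(1+O(\e))$, and
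\[
\|F_1\|_\omega+\delta^{-1}\|F_2\|_\omega+\|\p_mF_2\|_\omega\leq\mu,\qquad\iint_\Omega\omega|F_3w_m|\leq\eta^2 .
\]
The terms $F_2$ and $F_3$ vanish on $(-m_*,m_*)^2$.
\end{lemma}

\begin{proof}
Multiply Eq.\,\eqref{linear} for $w_i$ by $\zeta\chi_i$, sum over $i$, and put $c=\sum\chi_ic_i$. Let $F_3$ collect the terms containing a derivative of $\zeta$. Lemma \ref{lem:apriori} gives $\|F_3\|_\omega\lesssim e^{-\Lambda/10}$, while $\|w_m\|_\omega\leq Ce^{\Lambda/40}$. This proves the bound for $F_3$.

The other new terms involve only differences $w_i-w_j$, because
\begin{align*}
\sum_i[\LL,\chi_i]w_i&=\sum_{i,j}\chi_j[\LL,\chi_i](w_i-w_j),\\
w_i-\sum_j\chi_jw_j&=\sum_j\chi_j(w_i-w_j).
\end{align*}
When the supports of $\chi_i$ and $\chi_j$ meet, $w_i-w_j$ is zero or, up to sign, a band at a frequency comparable to $\xi_{p_i}$. Set
\[
F_2=\zeta\sum_{i,j}\chi_j\big(2\p_t\chi_i\,\p_t+\p_t^2\chi_i\big)(w_i-w_j).
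\]
The remaining terms carry a factor $a$ or $a_m$, and we put them in $\gamma F_1$. By Proposition \ref{prop:linear} and Lemma \ref{lem:LP}(2), the three norms in the statement are $\lesssim h\NN(1)+\eta$. Now use Eq.\,\eqref{N1}.
\end{proof}

We next treat $m$ as the time variable.

\begin{proposition}\label{prop:energy}
We have $\mu^2\leq Ch\eta^2/\delta$ and, almost everywhere,
\[
\omega E\leq C\eta^2/\delta^2\quad\text{for }m\leq m_*,\qquad\qquad E\leq Ch\eta^2/\delta\quad\text{for }m\leq-3r .
\]
\end{proposition}

\begin{proof}
Multiplying Eq.\,\eqref{weq} by $-2w_m$ and integrating in $t$ gives
\begin{equation}\label{Eprime}
E'=-\int\Big(\frac{a_m}{a}+2c\Big)aw_m^2\,\dd t-2\int(F_0+\gamma F_1+F_2+F_3)w_m\,\dd t .
\end{equation}
This is justified by mollification and Friedrichs' commutator lemma, since $a$ and $w$ are Lipschitz and $\LL w\in L^2$. In particular $E$ has an absolutely continuous representative.

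The coefficient in Eq.\,\eqref{Eprime} is
\[
-\Big(\frac{a_m}{a}+2c\Big)=6\Lambda\tanh(\Lambda X)\big(1+O(\e)\big)+O(1).
\]
It is at most $6.5\Lambda$ everywhere. For $m<-1/250$ we have $X<0$, and it is at most $C$. So the first integral in Eq.\,\eqref{Eprime} is at most $(-\omega'/\omega-\nu)E$, where $\nu=1$ for $m<0$ and $\nu=1/(2\delta)$ for $m>0$.

Multiply Eq.\,\eqref{Eprime} by $\omega$ and integrate up to $m_1\leq m_*$. In the term with $F_2$, integrate by parts in $m$ and use $|\omega'|\leq\omega/\delta$. Its boundary term is at most $C\mu(\omega E)^{1/2}(m_1)$, because Lemma \ref{lem:patch} gives $\sup_m\omega\int F_2^2\,\dd t\leq C\mu^2$. The other terms with $F_1$ and $F_2$ are at most $C\mu(\int_{-0.4}^{m_1}\omega E)^{1/2}$. By Young's inequality,
\begin{equation}\label{gron}
(\omega E)(m_1)+\int_{-0.4}^{m_1}\nu\omega E\,\dd m\leq C\mu^2+C\iint_{m<m_1}\omega|F_0w_m| .
\end{equation}

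We have $|F_0|\leq Cr^{n-1}\one_{\square'}$ and $a\asymp\delta^2$ on $\square'$. So the last term is at most $C(\eta/\delta)\sup(\omega E)^{1/2}$. Also $\mu^2\leq2h\EE^2+2\eta^2/h$. Taking the supremum over $m_1$ and absorbing, we find
\[
\sup\omega E+\int\nu\omega E\,\dd m\leq C\eta^2/\delta^2 .
\]
In particular $\int_{-3r}^{m_*}\omega E\leq C\eta^2/\delta$.

For $m_1\leq-3r$ the last term in Eq.\,\eqref{gron} vanishes. Hence $\EE^2\leq C\mu^2+C\eta^2/\delta$. This gives first $\EE^2\leq C\eta^2/\delta$ and then $\mu^2\leq Ch\eta^2/\delta$. The last claim follows from Eq.\,\eqref{gron}, since $\omega\geq1$ for $m\leq0$.
\end{proof}

\subsection{A sign on the central geodesic}
Proposition \ref{prop:energy} says that the bump sends almost nothing to the left. This can be detected on the line $t=0$. Fix an odd function $\varphi\in C_c^\infty(\R)$, depending only on $n$, such that
\[
\varphi(y)=y^3\quad\text{for }|y|\leq4,\qquad\int y^j\varphi(y)\,\dd y=0\quad\text{for }0\leq j<2n .
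\]

\begin{proposition}\label{prop:sign}
For $h$ small, every $C^{1,1}$ isometric immersion satisfying Eq.\,\eqref{box} for an admissible pair obeys
\[
\int\varphi(x/r)\,L(0,x)\,\dd x<0 .
\]
\end{proposition}

\begin{proof}
Let $\tilde X(m)=S_{\xi_0}X(0,m)$, so that $X(0,m)=\tilde X(m)+w(0,m)$ for $|m|\leq m_*$. We have $\tilde X'=1+O(\e)$. For $|m|\leq Cr$, Proposition \ref{prop:energy} gives $E\leq C\eta^2/\delta^2$, and so $|w|\leq C\eta/\delta=o(r)$. Hence $\phi(m):=\varphi(\tilde X(m)/r)$ is supported in $|m|\leq Rr$ for a constant $R\geq4$.

Put $c_0=a(0,0)^{1/2}\asymp\delta$. Let $\vartheta(m)$ vanish for $m\leq-(R+2)r$ and equal $1$ for $m\geq-(R+1)r$, with $|\vartheta'|\leq C/r$. We test Eq.\,\eqref{weq} with the Lipschitz function
\[
\Psi(t,m)=\vartheta(m)\,\phi(m+c_0|t|).
\]
It is supported in a rectangle $\mathcal R=\{|t|\leq Cr/\delta,\ |m|\leq Cr\}$, on which $F_2=F_3=0$. Thus
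\begin{equation}\label{test}
\iint(aw_m\Psi_m-w_t\Psi_t)=\iint(c\,a\,w_m+F_0+\gamma F_1)\Psi .
\end{equation}
On $\mathcal R$ we have $|a-c_0^2|\leq C\delta r/\tau\leq\delta^6$. Moreover
\[
\iint_{\mathcal R}|w_m|\leq Cr^{n+2}\delta^{-5/2},\qquad\iint_{\mathcal R}\gamma|F_1|\leq C\delta^{1/2}r\mu\leq Cr\eta .
\]
So, at a cost of $o(r^{n+1})$, we may replace $a$ by $c_0^2$ on the left of Eq.\,\eqref{test} and keep only $F_0$ on the right.

For the left side, with $\phi$ evaluated at $m+c_0|t|$,
\[
c_0^2w_m\Psi_m-w_t\Psi_t=c_0\,{\rm sgn}(t)\,(w_m\Psi_t-w_t\Psi_m)+\vartheta'\phi\,\big(c_0^2w_m+c_0\,{\rm sgn}(t)\,w_t\big).
\]
The first term is a Jacobian on each half-plane, and its integral is $2c_0\int w(0,m)\phi'(m)\,\dd m$. The second is supported in $m\leq-3r$. By Proposition \ref{prop:energy}, its integral is bounded in absolute value by
\[
C\delta\,(h\eta^2/\delta)^{1/2}(r/\delta)^{1/2}=Ch^{1/2}r^{n+1}.
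\]

For the right side, Eq.\,\eqref{A2} shows that on $\square'$
\[
F_0=H^{-2}r^{n-1}\big[B_{xxx}(t/r,m/r)+O(\e)+o(1)\big],\qquad\Psi=(m/r)^3+O(\e)+o(1).
\]
Since $\iint x^3B_{xxx}=-6$, we get $\iint F_0\Psi\leq-5H^{-2}r^{n+1}$. Altogether,
\begin{equation}\label{wsign}
\int w(0,m)\phi'(m)\,\dd m\leq-\frac{2r^{n+1}}{H^2c_0}.
\end{equation}

We now return to the coordinate $x$. Put $q=(\tilde X^{-1})'/A^0(0,\cdot)$. Then $q\asymp1$, $|q^{(j)}|\leq C_j\xi_0^j$, and $r\xi_0\leq\delta^4$. Use the last statement of Proposition \ref{prop:lag} and Eq.\,\eqref{hatA}, and expand to first order in $w$:
\begin{align*}
\frac1H\int\varphi(x/r)L(0,x)\,\dd x&=\int\frac{\varphi(X/r)}{A(0,X)}\,\dd m\\
&=\int\varphi(x/r)q(x)\,\dd x+\int q(\tilde X)\,w(0,m)\,\phi'\,\dd m+O\Big(r^{n+2}+\frac{r\eta}{\delta}+\frac{\eta^2}{r\delta^2}\Big).
\end{align*}
The error term is $O(r^{n+1})$. So is the first integral, since the moment conditions bound it by $Cr(r\xi_0)^{2n}$. Replacing $q(\tilde X)$ by $q(0)$ in the second integral costs at most $Cr\xi_0\eta/\delta\leq Cr^{n+1}$. By Eq.\,\eqref{wsign}, the total is at most $-r^{n+1}/(C\delta)+Cr^{n+1}$, which is negative.
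\end{proof}

All smallness conditions on $\e$ have now been imposed. They involve only numerical constants and the fixed functions $B$ and $\psi$. We can deduce:

\begin{theorem}\label{thm:patch}
There is an absolute constant $\e>0$ with the following property. Let $n\geq5$ and $H>0$, and let $h$ be sufficiently small. Then $([-3,3]^2,g_h)$ has no $C^{1,1}$ isometric immersion into $\R^3$ with $|\two-H\,\dd x^2|\leq\e H$ almost everywhere.
\end{theorem}

\begin{proof}
Suppose that $f$ is such an immersion. By Lemma \ref{lem:charts}, Proposition \ref{prop:sign} applies both to $f$ and to $f\circ\Phi$, with the same normal. Since $\Phi(0,x)=(0,-x)$, we obtain
\[
\int\varphi(x/r)L(0,x)\,\dd x<0\qquad\text{and}\qquad\int\varphi(x/r)L(0,-x)\,\dd x<0 .
\]
This is impossible, because $\varphi$ is odd.
\end{proof}

\section{Metrics Without Local Isometric Immersions}

Let $Z$ be a compact, nowhere dense subset of the interior of $\D$. Consider the smooth metrics on $\D$ that have $\kappa\leq0$ and are flat near $Z$. Let $\XX_Z$ be their closure in the space of all smooth metrics on $\D$, with the $C^\infty$ topology. It contains $\geu$ and is completely metrisable, so Baire's theorem applies. Its elements have $\kappa\leq0$, and $\kappa=0$ on $Z$.

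\begin{lemma}\label{lem:dense}
If $U$ meets $Z$, then $\FF(U,\theta)\cap\XX_Z$ is nowhere dense in $\XX_Z$.
\end{lemma}

\begin{proof}
Let $g$ have $\kappa\leq0$ and be flat near $Z$, and let $n\geq5$. By Proposition \ref{prop:closed}, it suffices to approximate $g$ in $C^n$ by elements of $\XX_Z\setminus\FF(U,\theta)$.

Choose $z_0\in U\setminus Z$ near which $g$ is flat. For small $\lambda>0$, take coordinates centred at $z_0$ in which $g=\lambda^2(\dd t^2+\dd x^2)$ and $\theta(z_0)$ is a positive multiple of $\dd x$. With $H=\lambda|\theta(z_0)|_g^2$ we have
\begin{equation}\label{theta}
\lambda^{-1}\theta\otimes\theta=H\big(\dd x^2+O(\lambda)\big)\qquad\text{on }[-3,3]^2 .
\end{equation}
Green's function of $g$ provides a function $\GG$ that is smooth and $g$-harmonic on $\D\setminus\{z_0\}$ and has a logarithmic pole at $z_0$. Normalise it so that $\GG-\log|(t,x)|=O(\lambda)$ in $C^1$ on the disc $|(t,x)|\leq e^7$. Fix $\lambda$ so small that this disc lies in the flat part of $U\setminus Z$ and contains $\{\GG\leq6\}$. We may also assume that $\nabla\GG\neq0$ there, that $[-3,3]^2\subset\{\GG<2\}$, and that the error in Eq.\,\eqref{theta} is below $\e/10$.

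Let $\chi$ be a cut-off equal to $1$ on $\{\GG\leq3\}$ and supported in $\{\GG<4\}$. Put
\[
g'=g+\lambda^2\chi\,(g_h-\geu).
\]
By Eq.\,\eqref{close}, $g'\to g$ in $C^n$ as $h\to0$. The curvature of $g'$ is non-positive outside the annulus $\mathcal A=\{3\leq\GG\leq4\}$, and it tends to zero uniformly on $\mathcal A$.

To correct the sign on $\mathcal A$, choose a smooth convex function $\Theta$ such that $\Theta=0$ on $(-\infty,2]$, $\Theta''\geq\Theta'>0$ on $(2,5]$, and $\Theta''=0$ on $[6,\infty)$. Then
\[
\Delta_{g'}\Theta(\GG)=\Theta''|\nabla\GG|_{g'}^2+\Theta'\Delta_{g'}\GG .
\]
Here $\Delta_{g'}\GG$ vanishes on $\{\GG\geq4\}$ and tends to zero uniformly on $\{2\leq\GG\leq4\}$. So for small $h$ the function $\Delta_{g'}\Theta(\GG)$ is non-negative and vanishes on $\{\GG\geq6\}$. On $\mathcal A$ it has a positive lower bound independent of $h$.

Hence there are numbers $s_h\to0^+$ such that $g''=e^{2s_h\Theta(\GG)}g'$ has curvature
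\[
e^{-2s_h\Theta(\GG)}\big(\kappa_{g'}-s_h\Delta_{g'}\Theta(\GG)\big)\leq0 .
\]
The metric $g''$ is flat near $Z$, tends to $g$ in $C^n$, and equals $\lambda^2g_h$ on $[-3,3]^2$.

Suppose that $f$ is an immersion of $(U,g'')$ satisfying Eq.\,\eqref{class}. Then $f/\lambda$ is an isometric immersion of $([-3,3]^2,g_h)$. By Eq.\,\eqref{theta}, it has $|\two-H\,\dd x^2|\leq\e H$ for small $h$. This contradicts Theorem \ref{thm:patch}.
\end{proof}

\begin{proposition}\label{prop:generic}
There is a dense set of metrics in $\XX_Z$ with the following two properties. First, $\kappa<0$ on $\D\setminus Z$. Second, every $C^2$ isometric immersion of a neighbourhood of a point $z\in Z$ has $\two(z)=0$.
\end{proposition}

\begin{proof}
Let $K\subset\D\setminus Z$ be compact. The condition $\kappa<0$ on $K$ is open. It is also dense. Indeed, let $g\in\XX_Z$ be flat near $Z$, and solve $\Delta_gv=\chi$, where $\chi\geq0$ is positive on $K$ and vanishes near $Z$. Then $e^{2sv}g$ satisfies the condition for every $s>0$.

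By Lemma \ref{lem:dense} and Baire's theorem, there is a dense set of $g\in\XX_Z$ which have $\kappa<0$ off $Z$, and which lie in no $\FF(U,\theta)$ with rational data and $U\cap Z\neq\emptyset$.

Suppose that such a metric has a $C^2$ immersion near $z\in Z$ with $\two(z)\neq0$. Since $\kappa(z)=0$, the Gauss equation shows that $\two(z)$ has rank one. For a suitable choice of normal, $\two(z)=\theta_0\otimes\theta_0$. By continuity, Eq.\,\eqref{class} holds for a rational $\theta$ near $\theta_0$ and a small rational disc $U\ni z$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
There is a $C^\infty$ metric on $\D$ with $\kappa\leq0$ such that no neighbourhood of the origin admits a $C^2$ isometric immersion into $\R^3$. Such metrics are dense in $\XX_{\{0\}}$. In particular, they exist in every $C^\infty$ neighbourhood of the Euclidean metric.
\end{theorem}

\begin{proof}
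Let $g_0$ have $\kappa\leq0$ and be flat near the origin. For large $j_0$ we have $g_0\in\XX_Z\subset\XX_{\{0\}}$, where
\[
Z=\{0\}\cup\bigcup_{j\geq j_0}\{|z|=1/j\}.
\]
Take $g$ close to $g_0$ as in Proposition \ref{prop:generic}, and suppose that it has a $C^2$ isometric immersion near $0$.

For large $j$, the $C^1$ Gauss map $\nn$ sends $\{|z|\leq1/j\}$ into an open hemisphere, on which the area form is exact. Since $\two=0$ on the circle $|z|=1/j$, the map $\nn$ is constant there. By the Gauss equation and Stokes' theorem,
\[
\int_{|z|\leq1/j}\kappa\,\dd{\rm vol}_g=0 .
\]
But $\kappa<0$ almost everywhere, a contradiction.
\end{proof}

\begin{theorem}\label{thm:isolated}
There is a $C^\infty$ metric on $\D$ with $\kappa<0$ on $\D\setminus\{0\}$ such that no neighbourhood of the origin admits a $C^{2,\alpha}$ isometric immersion into $\R^3$, for any $\alpha>0$.
\end{theorem}

\begin{proof}
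For $j\geq2$, consider the metrics in $\XX_{\{0\}}$ for which $\{|z|\leq1/j\}$ has an isometric immersion of $C^{2,1/j}$ norm at most $j$. This set is closed by the Arzel\`a--Ascoli theorem. It is nowhere dense by Theorem \ref{thm:main}. Every metric in $\XX_{\{0\}}$ with a $C^{2,\alpha}$ immersion near the origin lies in one of these sets.

By the proof of Proposition \ref{prop:generic}, the metrics with $\kappa<0$ off the origin form a residual subset of $\XX_{\{0\}}$. Baire's theorem completes the proof.
\end{proof}

\section{Conclusions}

Theorem \ref{thm:patch} shows that the Gauss--Codazzi equations of a nearly Euclidean, negatively curved metric may have no solution in a prescribed box around a form of rank one. Weak rigidity makes this obstruction stable. Theorems \ref{thm:main} and \ref{thm:isolated} then show that the sign condition $\kappa\leq0$ does not imply local isometric embeddability. So some further hypothesis, such as that of \cite{hhl}, is necessary. In both examples $\kappa$ vanishes to infinite order at the origin.

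We return to the preprint \cite{ny1}. Its Lemma 2.2 asserts that there is a function $v\in C_c^\infty(\{|x|<1.1\})$ which is subharmonic in the unit disc, vanishes on $\{x_1<0.9,\ |x|\geq1\}$, and has $\int_Tv\,\dd s<0$. Here $T$ consists of three segments at equal angles. They join a point $(c,0)$, with $c$ close to $-0.8$, to the unit circle, and one of them ends at $(-1,0)$. Now let
\[
F=\max\Big\{0,\ \tfrac12|x_2|-\tfrac{\sqrt3}{2}(x_1-c)\Big\}.
\]
Then $\Delta F$ is arclength on the three rays that extend $T$, and $v$ vanishes on these rays outside $T$. Also $\Delta v\geq0$ wherever $F>0$. Hence $\int_Tv\,\dd s=\iint F\Delta v\geq0$, and no such $v$ exists. Our proofs use no result of \cite{ny1}.

Two questions are left open. We do not know whether every smooth metric with $\kappa\leq0$ has a local $C^{1,1}$ isometric immersion, since the continuity of $\two$ is used in Proposition \ref{prop:generic}. We also do not know whether $C^{2,\alpha}$ can be replaced by $C^2$ in Theorem \ref{thm:isolated}.

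\begin{thebibliography}{99}

\bibitem{bony} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{14} (1981), 209--246.

\bibitem{cz} C. Castro and E. Zuazua, Concentration and lack of observability of waves in highly heterogeneous media, \emph{Arch. Ration. Mech. Anal.} \textbf{164} (2002), 39--72.

\bibitem{csw} G.-Q. Chen, M. Slemrod and D. Wang, Isometric immersions and compensated compactness, \emph{Comm. Math. Phys.} \textbf{294} (2010), 411--437.

\bibitem{cs} F. Colombini and S. Spagnolo, Some examples of hyperbolic equations without local solvability, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{22} (1989), 109--125.

\bibitem{hh} Q. Han and J.-X. Hong, \emph{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, American Mathematical Society, 2006.

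\bibitem{hhl} Q. Han, J.-X. Hong and C.-S. Lin, Local isometric embedding of surfaces with nonpositive Gaussian curvature, \emph{J. Differential Geom.} \textbf{63} (2003), 475--520.

\bibitem{hk} Q. Han and M. Khuri, On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign, \emph{Comm. Anal. Geom.} \textbf{18} (2010), 649--704.

\bibitem{khuri} M. Khuri, Counterexamples to the local solvability of Monge--Amp\`ere equations in the plane, \emph{Comm. Partial Differential Equations} \textbf{32} (2007), 665--674.

\bibitem{li} S. Li, On the existence of $C^{1,1}$ isometric immersions of several classes of negatively curved surfaces into $\R^3$, arXiv:1801.06767.

\bibitem{lin1} C.-S. Lin, The local isometric embedding in $\R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature, \emph{J. Differential Geom.} \textbf{21} (1985), 213--230.

\bibitem{lin2} C.-S. Lin, The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 867--887.

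\bibitem{ny1} N. Nadirashvili and Y. Yuan, Counterexamples for local isometric embedding, preprint (2002), arXiv:math/0208127.

\bibitem{ny2} N. Nadirashvili and Y. Yuan, Improving Pogorelov's isometric embedding counterexample, \emph{Calc. Var. Partial Differential Equations} \textbf{32} (2008), 319--323.

\bibitem{oai} OpenAI, A smooth metric with no local isometric immersion into three-space, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem{pog} A. V. Pogorelov, An example of a two-dimensional Riemannian metric that does not admit a local realization in $E_3$, \emph{Dokl. Akad. Nauk SSSR} \textbf{198} (1971), 42--43.

\bibitem{wagner} D. H. Wagner, Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions, \emph{J. Differential Equations} \textbf{68} (1987), 118--136.

\bibitem{yau} S.-T. Yau, Review of geometry and analysis, \emph{Asian J. Math.} \textbf{4} (2000), 235--278.

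\end{thebibliography}

\end{document}
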